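# Spider diffusions with a measurable spinning measure: existence and a phase transition for uniqueness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Martinez and Ohavi proved that the martingale problem for a Walsh spider whose spinning measure depends on time and on its own local time is well posed for Lipschitz data. We study arbitrary Borel spinning measures. A solution always exists. Uniqueness depends on the ratio of the largest to the smallest diffusion coefficient at the vertex. There is a universal constant $\kappa_*$, with $5.8<\kappa_*<38.2$, such that uniqueness holds for every spinning measure below $\kappa_*$ and fails for some spinning measure above it. It can fail with two rays and constant diffusion coefficients, from every starting point. A related construction shows that uniqueness in law fails for uniformly elliptic planar diffusions with time-dependent Borel coefficients.

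## 1. Introduction

Consider a star of $I\ge2$ half-lines glued at a vertex. Write its points as $X=(x,i)$, where $x$ is the distance to the vertex and $i$ is the ray. Fix $T>0$ and put $D=[0,T]\times[0,\infty)$. The data are coefficients $\sigma_j(t,x,l)$ and $b_j(t,x,l)$ on each ray, and a *spinning measure* $\alpha(t,l)$, which is a probability vector on the rays.

A solution of the martingale problem (MP) from $(t_0,X_0,l_0)$, $t_0<T$, is a law on continuous paths $(X_t,l_t)_{t_0\le t\le T}$ with this initial value and the following properties. The process $l$ is nondecreasing and grows only when $x_t=0$. For every $f$ that is continuous at the vertex and $C_b^{1,2}$ on each ray,

$$f_{i_t}(t,x_t)-\int_{t_0}^t\Big(\partial_t+\tfrac12\sigma_{i_u}^2\partial_{xx}+b_{i_u}\partial_x\Big)f_{i_u}(u,x_u)\,du-\sum_j\int_{t_0}^t\alpha_j(u,l_u)\,\partial_xf_j(u,0)\,dl_u$$

is a martingale. Here $\sigma$ and $b$ are evaluated at $(u,x_u,l_u)$.

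### Previous results

For a fixed spinning measure there is a general theory [BPY, FS, KY]. With two rays and $\sigma\equiv1$, Borel dependence on $t$ alone was treated in [W, EM], and dependence on $l$ alone in [BBKM]. Frikha and Li [FL] treat Hölder coefficients depending on the local time, without a skew term.

For (MP) itself, the best result I know is that of Martinez and Ohavi [MO1], developed further in [MO2]. It states that (MP) is well posed if $\sigma,b,\alpha$ are bounded and Lipschitz in all variables and the $\sigma_j$ and $\alpha_j$ are bounded away from zero.

The model was introduced in order to control the spinning measure [O]. Feedback controls are usually discontinuous, so the basic question is whether a Borel rule $\alpha(t,l)$ defines a process.

### New results

Throughout we assume only the following.

> **(S)** The functions $\sigma_j,b_j,\alpha_j$ are bounded and Borel, $\inf\sigma_j>0$, and $\sigma_j$ is Lipschitz in $(t,x)$, uniformly in $l$.

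Define the *contrast* $K$ and the *vertex speed* $h$ by

$$K(t,l)=\frac{\max_j\sigma_j(t,0,l)}{\min_j\sigma_j(t,0,l)},\qquad \frac1{h(t,l)}=\sum_j\frac{\alpha_j(t,l)}{\sigma_j(t,0,l)}.\tag{1}$$

**Theorem 1 (existence).** (MP) has a solution from every initial point.

**Theorem 2 (phase transition).** There is a universal constant $\kappa_*$, with

$$3+2\sqrt2\ \le\ \kappa_*\ \le\ \kappa_1:=(14/3)^{26/11}=38.13\ldots,$$

such that the following holds for every $I\ge2$ and all $\sigma,b$ for which the $\sigma_j(\cdot,0,\cdot)$ are continuous.

(a) If $K<\kappa_*$ everywhere, then (MP) is well posed for every Borel spinning measure.

(b) If $K>\kappa_*$ somewhere, then there is a Borel spinning measure with $\inf\alpha_j>0$ for which (MP) has more than one solution from some initial point.

**Theorem 3.**

(a) Suppose that near each point of $D$ one can write $h=f(t)g(l)k(t,l)$, where the factors are Borel, bounded and bounded away from zero, and $\sup k/\inf k<3+2\sqrt2$. Then (MP) is well posed.

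(b) Suppose that $\min_j\sigma_j(t,0,l)\le c$ and $\max_j\sigma_j(t,0,l)\ge39c$ on $D$, for some constant $c$. Then there is a Borel $\alpha$ with $\inf\alpha_j>0$ for which uniqueness fails from *every* initial point. If the $\sigma_j$ are constants, $\alpha$ can be chosen to take only two values.

When the $\sigma_j(\cdot,0,\cdot)$ are continuous, part (a) gives well-posedness at any contrast if $\alpha$ is continuous in one variable, locally uniformly in the other. This covers all continuous $\alpha$, all Borel $\alpha(t)$ and all Borel $\alpha(l)$. It contains the theorem of [MO1].

For two rays, part (b) concerns an equation on the real line. There is a two-valued Borel function $\beta$ with $|\beta|<1$ for which

$$dY_t=(\mathbf 1_{Y_t\le0}+39\cdot\mathbf 1_{Y_t>0})\,dW_t+\beta(t,L_t)\,dL_t$$

has solutions with different laws. Here $L$ is the symmetric local time of $Y$ at zero.

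For ordinary diffusions with bounded, Borel, uniformly elliptic coefficients, uniqueness in law holds in dimension one, and in dimension two for time-independent coefficients [SV, §7.3]. It fails in dimension three [N, S]. I have not found the remaining case in the literature. A variant of our construction settles it.

**Theorem 4.** There are positive Borel functions $a_1,a_2$ on $\mathbb R\times\mathbb R^2$, taking finitely many values, for which
$$dX^k_t=\sqrt{a_k(t,X_t)}\,dW^k_t\quad(k=1,2),\qquad X_0=0,$$
has solutions with different laws.

I do not determine the exact value of $\kappa_*$ or what happens at $K=\kappa_*$.

### Method

We reduce (MP) exactly to an ordinary differential equation driven by a $\frac12$-stable subordinator. Sections 2–4 study this equation. Existence rests on an entropy estimate that plays the role of Krylov's inequality. Uniqueness rests on an $L^2$ estimate. Non-uniqueness uses iterated homogenization, an idea due to Nadirashvili and Safonov; the new point is to make it work for a single scalar coefficient. Section 5 proves the reduction and Theorems 1–3. Section 6 proves Theorem 4 and is independent of the rest.

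## 2. The vertex equation

Let $B$ be a Brownian motion in a filtration $(\mathcal F_t)$ satisfying the usual conditions. Put $\tau_s=\inf\{t:B_t<-s\}$ and $\mathcal G_s=\mathcal F_{\tau_s}$. Then $\tau$ is a $(\mathcal G_s)$-subordinator, and $\tau_x$ has density
$$p_x(t)=x(2\pi t^3)^{-1/2}e^{-x^2/2t}\mathbf 1_{t>0}.$$
Its generator is
$$\Lambda\varphi(t)=\int_0^\infty\frac{\varphi(t+u)-\varphi(t)}{\sqrt{2\pi u^3}}\,du,$$
and $\Lambda e^{\mathrm i\omega t}=-\psi(\omega)e^{\mathrm i\omega t}$ with $\psi(\omega)=|\omega|^{1/2}(1-\mathrm i\operatorname{sgn}\omega)$.

A *coefficient* is a Borel function $h:\mathbb R^2\to[m,M]\subset(0,\infty)$. Given an $\mathcal F_0$-measurable $Z_0=(S_0,\lambda_0)$, put $S=S_0+\tau$. The *vertex equation* is

$$\lambda_s=\lambda_0+\int_0^sh(S_r,\lambda_r)\,dr.\tag{2}$$

Solutions are required to be $(\mathcal G_s)$-adapted, and we write $Z=(S,\lambda)$. A solution is *strong* if it is adapted to the completed filtration of $(Z_0,\tau)$. Call $h$ *good* if, on every such space, any two solutions with the same $Z_0$ agree almost surely.

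This setting is preserved by restarting at a finite $(\mathcal G_s)$-stopping time and by conditioning on $Z_0$. In particular, goodness need only be tested for deterministic $Z_0$. By Brownian scaling, goodness is invariant under

$$h\mapsto c\,h\Big(\frac{t-t_0}{r^2},\frac{l-l_0}{cr}\Big),\qquad c,r>0.\tag{3}$$

**Lemma 5 (occupation estimate).** Let $\lambda$ be any adapted Lipschitz process with $m\le\lambda'\le M$. For every Borel set $E\subset\mathbb R^2$ with $|E|\le\frac12$,
$$\mathbb E\int_0^R\mathbf 1_E(S_s,\lambda_s)\,ds\le\frac{C(m,M,R)}{\log(1/|E|)}.$$

*Proof.* We may take $Z_0=0$. Let $s(\cdot)$ be the inverse of $\lambda$, and let $L=MR$. For $x,t>0$ put
$$H(l,x,t)=\mathbb E\,p_x(t-S_{s(l)}),\qquad G(l,x,t)=\mathbb E\big[s'(l)\,p_x(t-S_{s(l)})\big].$$
We have $H>0$ because $S_{s(l)}\le\tau_{l/m}$. Both functions solve $\partial_t=\frac12\partial_{xx}$.

Since $p_x*p_y=p_{x+y}$, the operator $\Lambda$ sends $p_x(t-\cdot)$ to $\partial_xp_x(t-\cdot)$. Dynkin's formula at the bounded stopping time $s(l)$ therefore gives $\partial_lH=\partial_xG$.

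Set $a=G/H\in[1/M,1/m]$ and $w=H_x/H$. Direct differentiation gives

$$(\tfrac12\partial_{xx}-\partial_t)(Ha^2)=Ha_x^2,\qquad(\tfrac12\partial_{xx}-\partial_t)(Hw^2)=Hw_x^2,\tag{4}$$

$$\partial_l(Hw^2)=\partial_x(Haw^2+2Hwa_x)-2Hw_xa_x.\tag{5}$$

We first record some bounds. The ratio $x^k\partial_x^kp_x/p_x$ is a polynomial in $x^2/t$, and $x^2/\tau_x$ is distributed as the square of a standard Gaussian. By Jensen's inequality, $x^k\partial_x^kH/H$ and $x^k\partial_x^kG/H$ have moments of all orders under the probability measure $H\,dt$, bounded uniformly in $(l,x)$. The same holds for $x^k\partial_x^ka$ and $x^{k+1}\partial_x^kw$, which are polynomials in these ratios.

Also $H$, $Ha^2$ and $Hw^2$ vanish as $t\to0$ and as $t\to\infty$. For the last, use $Hw^2\le\mathbb E[((\partial_xp_x)^2/p_x)(t-S_{s(l)})]$. These facts justify the integrations by parts below and bound the boundary terms arising from (4) and (5) independently of $\varepsilon$.

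Write
$$[F]=\int_0^L\!\int_\varepsilon^1\!\int_0^\infty FH\,dt\,dx\,dl,\qquad N=[xw^2]<\infty.$$
Integrating the two identities (4) against $x$ and $x^3$ respectively gives
$$[xa_x^2]\le C,\qquad[x^3w_x^2]\le3N+C.$$
Integrating (5) against $x^2$ and applying Cauchy–Schwarz gives
$$N/M\le[xaw^2]\le C+2[x|wa_x|]+[x^2|w_xa_x|]\le C+C\sqrt{N+1}.$$
Hence $N\le C$.

Let $\Phi(y)=(1+y)\log(1+y)-y$ and $e(l,x)=\int\Phi(H)\,dt$. Then
$$e_{xx}=\int\Phi''(H)H_x^2\,dt\le\int Hw^2\,dt.$$
Jensen's inequality gives $e_x\le0$, and $e,e_x$ are bounded at $x=1$. Therefore
$$\int_0^Le(l,\varepsilon)\,dl\le C+\int_0^L\!\int_\varepsilon^1xe_{xx}\,dx\,dl\le C.$$
It follows that, for every $y>0$,
$$\iint_{E\cap\{0\le l\le L\}}H(l,\varepsilon,t)\,dt\,dl\le y|E|+Cy/\Phi(y).$$
As $\varepsilon\to0$, the measures $H\,dt\,dl$ converge weakly to $\mathbb P(S_{s(l)}\in dt)\,dl$. The bound passes to the limit for open $E$, and then for Borel $E$ by outer regularity. Take $y=|E|^{-1/2}$ and use $ds\le dl/m$. ∎

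The next argument uses a monotone approximation device from [GP].

**Lemma 6.** Let $h_n$ be Lipschitz coefficients with values in $[m,M]$ that converge almost everywhere to a coefficient $h$. Let $\lambda^n$ be their solutions. Then (2) has strong solutions $\underline\lambda,\overline\lambda$ with
$$\underline\lambda\le\liminf\lambda^n\le\limsup\lambda^n\le\overline\lambda.$$
In particular, (2) has a strong solution for every coefficient.

*Proof.* We first prove a closure property. Suppose that coefficients $g_n$ with common bounds converge a.e. to $g$, and that corresponding solutions $Z^n$ converge pointwise to $Z$. For bounded continuous $\tilde g$,
$$|g_n(Z^n)-g(Z)|\le|g_n-\tilde g|(Z^n)+|\tilde g(Z^n)-\tilde g(Z)|+|\tilde g-g|(Z).$$
Choose a box that contains all the paths up to time $R$ with high probability, and choose $\tilde g$ close to $g$ in measure on that box. Lemma 5 then shows that $\mathbb E\int_0^R|g_n(Z^n)-g(Z)|\,ds\to0$. So $Z$ solves the equation for $g$.

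The solutions for the Lipschitz coefficients $\max_{n\le j\le k}h_j$ dominate $\lambda^n$, increase in $k$ and decrease in $n$. Let $k\to\infty$ and then $n\to\infty$. The closure property, used twice, yields $\overline\lambda$. Minima yield $\underline\lambda$. ∎

Consequently, a solution defined up to a stopping time can always be continued.

## 3. Uniqueness at low contrast

**Proposition 7.** Let $h=f(t)g(l)k(t,l)$, with Borel factors that are bounded and bounded away from zero. Suppose $m_0\le k\le M_0$ and $M_0/m_0<3+2\sqrt2$. Then $h$ is good.

*Proof.* The change of variable $l\mapsto\int_0^ldu/g(u)$ reduces to $g=1$.

The *Green measure* of a solution is $\mu(\varphi)=\mathbb E\int_0^\infty e^{-s}\varphi(Z_s)\,ds$. It suffices to show that all solutions from $Z_0$ have the same Green measure. Indeed, the maximum and minimum of two solutions are solutions, and testing against $\arctan l$ then shows that they coincide.

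**Step 1: regular initial laws.** Suppose that both $Z_0$ and $S_0$ have bounded densities. Let $\mu_0$ be the density of $Z_0$, and put $\nu=h\mu$. Dynkin's formula for $e^{\mathrm i(\omega t+\xi l)}$ gives

$$(1+\psi(\omega))\hat\mu-\mathrm i\xi\hat\nu=\hat\mu_0.\tag{6}$$

We claim that any real $\mu,\nu,\mu_0\in L^2(\mathbb R^2)$ satisfying (6) and

$$(\nu-m_0f\mu)(M_0f\mu-\nu)\ge0\tag{7}$$

obey $\|\mu\|_2\le C\|\mu_0\|_2$.

Fix $\xi\ne0$ and take inner products in $L^2(d\omega)$. With $q=\langle\hat\nu,\hat\mu\rangle$, equation (6) gives
$$\mathrm i\xi q=\|\hat\mu\|^2+\langle\psi\hat\mu,\hat\mu\rangle-\langle\hat\mu_0,\hat\mu\rangle.$$
Recall that $|\operatorname{Im}\psi|=\operatorname{Re}\psi$. If $\|\hat\mu\|\ge2\|\hat\mu_0\|$, the right side lies in the sector $|\operatorname{Im}|\le\operatorname{Re}$, so $|\operatorname{Re}q|\le|q|/\sqrt2$. Otherwise $|q|\le2\|\hat\nu\|\|\hat\mu_0\|$.

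Put $P=\|\nu/\sqrt f\|_2$ and $Q=\|\mu\sqrt f\|_2$. Write $q$ as an integral in $t$ by Plancherel's theorem, apply Cauchy–Schwarz with the weight $f(t)$, and integrate in $\xi$. This gives
$$\int\nu\mu\le PQ/\sqrt2+CP\|\mu_0\|_2.$$
Dividing (7) by $f$ and integrating, we obtain
$$P^2+m_0M_0Q^2\le\frac{m_0+M_0}{\sqrt2}PQ+CP\|\mu_0\|_2.$$
The hypothesis says exactly that $(m_0+M_0)^2<8m_0M_0$, so the claim follows.

Now let $\mu$ be a Green measure. Its $t$-marginal has a bounded density, so mollifying in $l$ puts $\mu$ and $\nu$ in $L^2$. This mollification preserves (6) and the inequalities $m_0f\mu\le\nu\le M_0f\mu$. The claim therefore shows that $\mu$ itself is in $L^2$. The difference of two Green measures satisfies (7), and satisfies (6) with $\mu_0=0$. Hence it vanishes.

**Step 2: a Hölder estimate.** This step is in the spirit of [BL]. Consider any Lipschitz coefficient with values in $[m,M]$, and a continuous $\varphi$ with $|\varphi|\le1$. Put $u(z)=\mathbb E_z\int_0^\infty e^{-s}\varphi(Z_s)\,ds$. We show that

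$$\operatorname{osc}_{Q_r}u\le Cr^\gamma,\qquad Q_r=z_0+[0,r^2]\times[0,r],\tag{8}$$

where $C$ and $\gamma\in(0,\frac14]$ depend only on $m,M$. Take $z_0=0$.

Let $\zeta$ be the time of the first jump of $S$ larger than $r^2$. It is exponential with mean $r\sqrt{\pi/2}$. The size of that jump has density $\frac r2y^{-3/2}\mathbf 1_{y>r^2}$. These two variables and the process of smaller jumps are independent.

With probability bounded below, the smaller jumps total at most $r^2$ up to time $2r/m$. During this time, the solution driven by them from any $z\in Q_r$ crosses $[r,2r]$ at speed at most $M$. Hence the law of $Z_\zeta$ dominates $c$ times the uniform law on $[3r^2,4r^2]\times[r,2r]$, with $c=c(m,M)>0$.

Moreover $Z_\zeta\in Q_{\Theta r}$, where $\Theta=1+(\sqrt{\tau_\zeta}+M\zeta)/r$. The law of $\Theta$ does not depend on $r$, and $\mathbb E\Theta^{1/2}<\infty$.

For $z,z'\in Q_r$, couple the two laws of $Z_\zeta$ so that the positions agree with probability at least $c$. Both positions lie in $Q_{\Theta'r}$, with $\Theta'\ge1$ and $\mathbb E\sqrt{\Theta'}\le C$. The strong Markov property gives $u(z)=\mathbb E_zu(Z_\zeta)+O(r)$. Put $N_\delta=\sup_{r\ge\delta}r^{-\gamma}\operatorname{osc}_{Q_r}u<\infty$. For $\delta\le r\le1$ we obtain
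$$|u(z)-u(z')|\le Cr+N_\delta\,r^\gamma\big((1-c)\,\mathbb E(\Theta')^{2\gamma}\big)^{1/2}.$$
For small $\gamma$ the last factor is less than one. Since $|u|\le1$, this bounds $N_\delta$ independently of $\delta$ and proves (8).

**Step 3: arbitrary initial laws.** Choose Lipschitz $h_n\to h$ a.e., with the same bounds as $h$, and let $u_n$ be the corresponding functions. Let $Z$ be any solution for $h$.

The variable $S_\zeta$ has a bounded density. So does $Z_\zeta$, because for $F\ge0$ the compensation formula gives
$$\mathbb EF(Z_\zeta)\le r^{-3}\,\mathbb E\int_0^\infty\!\!\int_{\mathbb R}F(t,\lambda_s)\,dt\,ds\le m^{-1}r^{-3}\iint F.$$
Restart at $\zeta$. Step 1 and Lemma 6 give
$$\lim_n\mathbb Eu_n(Z_\zeta)=\mathbb E\int_0^\infty e^{-s}\varphi(Z_{\zeta+s})\,ds=\mu(\varphi)+O(r).$$
By (8), $\mathbb E|u_n(Z_\zeta)-u_n(Z_0)|\le Cr^\gamma$ uniformly in $n$. Letting $r\to0$ gives $\mu(\varphi)=\lim_n\mathbb Eu_n(Z_0)$, which does not depend on the solution. ∎

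## 4. Non-uniqueness at high contrast

**Proposition 8.** For every $\kappa>\kappa_1$ there is a periodic Borel function $h:\mathbb R^2\to\{1,\kappa\}$ with the following property. From every $Z_0$, equation (2) has two strong solutions which differ on $[0,\rho]$ with positive probability, for every bounded stopping time $\rho$ with $\mathbb E\rho>0$.

We start from two coefficients $h^-<h^+$ and repeatedly add fast oscillations to both. The oscillations drive their values together while keeping their effective speeds apart. The following lemma is one step of this process. Write $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, with coordinates $(t,l)$ and normalized Lebesgue measure.

**Lemma 9.** Let $\kappa>\kappa_1$. There are an interval $J=[0,z_*]$ and smooth maps $h^\pm:J\to[1,\kappa]$, $\Psi:J\times\mathbb T^2\to J$ and $\chi^\pm:J\times\mathbb T^2\to\mathbb R$ such that:

1. $h^-<h^+$ on the interior $J^\circ$, while $h^\pm(0)=1$ and $h^\pm(z_*)=\kappa$.
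2. For $z\in J^\circ$, the function $\Psi(z,\cdot)$ has values in $J^\circ$, mean $z$, and standard deviation $e(z)=\varepsilon z(z_*-z)$, for a constant $\varepsilon>0$.
3. $1+\partial_l\chi^\pm>0$ and
$$\pm\big[h^\pm(\Psi)(1+\partial_l\chi^\pm)+\Lambda\chi^\pm-h^\pm(z)\big]\ge0.$$

*Proof.* Put $L=\log\kappa$ and
$$\Gamma(r)=\frac{r^2-2}{r^2+2r+2}.$$
We have $\Gamma(-\frac13)=-\frac{17}{13}$ and $\Gamma(-6)=\frac{17}{13}$. At both points $r\Gamma'(r)=-\frac{42}{169}$.

**The gap.** The function $\phi_0(v)=e^{-3v/13}-e^{-14v/13}$ solves
$$\phi_0''+\tfrac{17}{13}\phi_0'+\tfrac{42}{169}\phi_0=0.$$
It increases from $\phi_0(0)=0$ to its maximum at $v=\frac12\log\kappa_1$.

Let $c=(\log\kappa_1)/L<1$. Set $\phi(v)=\phi_0(cv)$ on $[0,L/2]$, and $\phi(L-v)=\phi(v)$. Then $\phi\in C^2$ and

$$\phi''+\tfrac{17}{13}|\phi'|+\tfrac{42}{169}\phi>0\quad\text{on }[0,L].\tag{9}$$

Indeed, on the first half the left side equals $\frac{17}{13}(c-c^2)\phi_0'(cv)+\frac{42}{169}(1-c^2)\phi_0(cv)$. After a small $C^2$ perturbation, $\phi$ is smooth, vanishes at the endpoints, is positive between them, and still satisfies (9).

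**The frequencies.** By (9), for each $v\in[0,L]$ one of $r=-\frac13$ and $r=-6$ satisfies
$$\phi''(v)-\Gamma(r)\phi'(v)-r\Gamma'(r)\phi(v)>0.$$
This inequality persists near $v$ with $r=\omega e^v$, for a suitable nonzero rational $\omega$.

Take a finite cover and a partition of unity. We obtain finitely many distinct rationals $\omega_k=p_k/q_k$, with $q_k\ge1$, and smooth functions $\eta_k$ with $\sum\eta_k^2=1$, such that

$$\phi''-g\phi'-g_1\phi>0\quad\text{on }[0,L].\tag{10}$$

Here
$$\gamma(v,v')=\sum_k\eta_k(v)^2\,\Gamma(\omega_ke^{v'}),\qquad g(v)=\gamma(v,v),\qquad g_1(v)=\partial_2\gamma(v,v).$$

**The two curves.** Let $v(z)$ solve $v'=\exp\int_0^vg$ with $v(0)=0$, and let $z_*$ be the point where it reaches $L$. Then $v''=g(v)v'^2$. Put
$$v_\pm=v\pm\delta\phi(v),\qquad h^\pm=e^{v_\pm}.$$
For small $\delta>0$ both $v_\pm$ are increasing, and property 1 holds. Expanding in $\delta$,

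$$v_\pm''-\gamma(v,v_\pm)\,v_\pm'^2=\pm\delta\,v'^2\,(\phi''-g\phi'-g_1\phi)(v)+O(\delta^2).\tag{11}$$

By (10), we can fix $\delta$ so that (11) has the strict sign $\pm$ on all of $J$.

**The correctors.** Put
$$Y(z,t,l)=\sqrt2\sum_k\eta_k(v(z))\cos(q_k^2t+p_kl),\qquad\Psi=z+e(z)Y.$$
The function $Y(z,\cdot)$ has mean zero and variance one, so property 2 holds for small $\varepsilon$.

Fix a sign and a value of $z$, and write $h,h',h''$ for $h^\pm$ and its derivatives at $z$. The operator $\mathcal L=h\partial_l+\Lambda$ is invertible on trigonometric polynomials of mean zero. It multiplies $e^{\mathrm i(q^2t+pl)}$ by $q(\mathrm i(r+1)-1)$, where $r=hp/q$. So the multiplier of $\partial_l\mathcal L^{-1}$ at this frequency has real part
$$\frac1h\operatorname{Re}\frac{\mathrm ir}{\mathrm i(r+1)-1}=\frac{1+\Gamma(r)}{2h}.$$

Set $\chi_1=-h'\mathcal L^{-1}Y$ and $R=\frac12h''Y^2+h'Y\partial_l\chi_1$. The mean of $R$ is
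$$\bar R=\frac12\Big[h''-\big(1+\gamma(v,v_\pm)\big)\frac{h'^2}h\Big]=\frac h2\big[v_\pm''-\gamma(v,v_\pm)v_\pm'^2\big].$$
By (11), $\pm\bar R$ is bounded below by a positive constant.

Finally, let $\chi^\pm=e\chi_1-e^2\mathcal L^{-1}(R-\bar R)$, with $e=e(z)$. Taylor's formula gives, uniformly on $J\times\mathbb T^2$,
$$h^\pm(\Psi)(1+\partial_l\chi^\pm)+\Lambda\chi^\pm=h+e^2\bar R+O(e^3).$$
Property 3 follows for small $\varepsilon$. ∎

*Proof of Proposition 8.* Let $z:\mathbb T^2\to J^\circ$ and $F:\mathbb T^2\to\mathbb R$ be smooth. Call $u$ a *$\pm$-barrier for $(z,F)$* if $u-l$ is smooth and periodic, $\partial_lu>0$, and
$$\pm\big(h^\pm(z)\partial_lu+\Lambda u-F\big)>0.$$

**Barriers survive one step.** For an integer $N$, put
$$z^N=\Psi\big(z(t,l),N^2t,Nl\big),\qquad u^N=u+N^{-1}(\partial_lu)\,\chi^\pm\big(z(t,l),N^2t,Nl\big).$$
For any smooth periodic function $V(t,t')$,
$$\Lambda[V(t,N^2t)]=N(\Lambda_{t'}V)(t,N^2t)+O(1).$$
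This follows from scaling, because a jump of size $y$ in the slow variable contributes $O(y\wedge1)$, which is integrable against the Lévy measure. Hence, uniformly,
$$\partial_lu^N=(1+\partial_l\chi^\pm)\,\partial_lu+O(1/N),$$
$$h^\pm(z^N)\partial_lu^N+\Lambda u^N=\big[h^\pm(\Psi)(1+\partial_l\chi^\pm)+\Lambda\chi^\pm\big]\partial_lu+\Lambda u+O(1/N).$$
On the right, the operators applied to $\chi^\pm$ act on its fast variables. By property 3, if $u$ is a $\pm$-barrier for $(z,F)$, then $u^N$ is one for $(z^N,F)$ when $N$ is large. Also $u^N\to u$ uniformly.

By property 2, as $N\to\infty$ we have $z^N-z\to0$ weakly in $L^2$ and $\|z^N-z\|_2\to\|e(z)\|_2$.

**Iteration.** Start with a constant $z_1\in J^\circ$ and put $z_{k+1}=z_k^{N_k}$. Once $z_n$ is constructed, choose a smooth periodic $f_n$ and a number $\delta_n>0$ with
$$h^-(z_n)<f_n-\delta_n<f_n+\delta_n<h^+(z_n).$$
Then $u=l$ is a $\pm$-barrier for $(z_n,f_n\pm\delta_n)$.

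At each stage only finitely many barriers must be carried forward. We can therefore choose the $N_k$ so large that the following hold, with $d_k=z_{k+1}-z_k$.

- For all $k\ge n$ there is a $\pm$-barrier $u$ for $(z_k,f_n\pm\delta_n)$ with $\sup|u-l|<\delta_n/n$.
- $|\langle d_k,z_j\rangle|\le2^{-k}$ for $j\le k$, and $\|e(z_k)\|_2\le\|d_k\|_2+2^{-k}$.

Since $\|z_{k+1}\|_2^2=\|z_k\|_2^2+\|d_k\|_2^2+O(2^{-k})$ and the $z_k$ are bounded, $\sum\|d_k\|_2^2<\infty$. Moreover
$$\|z_p-z_n\|_2^2=\sum_{n\le k<p}\|d_k\|_2^2+O(2^{-n}).$$
So $z_k$ converges in $L^2$. Its limit $z_\infty$ satisfies $e(z_\infty)=0$, that is, $z_\infty\in\{0,z_*\}$ a.e. By property 1, along a subsequence both $h^+(z_k)$ and $h^-(z_k)$ converge a.e. to the *same* Borel function $h$ with values in $\{1,\kappa\}$.

**Two solutions.** Let $Z^{k,\pm}=(S,\lambda^{k,\pm})$ be the solutions for $h^\pm(z_k)$. Apply Lemma 6 to the two subsequences, interleaved, to obtain $\underline\lambda$ and $\overline\lambda$. Dynkin's formula for the barriers gives, for $k\ge n$,
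$$\pm\,\mathbb E\Big[\lambda^{k,\pm}_\rho-\lambda_0-\int_0^\rho f_n(Z^{k,\pm}_s)\,ds\Big]\ge\delta_n\Big(\mathbb E\rho-\frac2n\Big).$$
Suppose $\underline\lambda=\overline\lambda$ on $[0,\rho]$ almost surely. Then the two expectations have the same limit along the subsequence. Adding the two inequalities gives $\mathbb E\rho\le2/n$ for every $n$, a contradiction. ∎

Define
$$\kappa_*=\sup\{\kappa\ge1:\text{ every coefficient with values in }[1,\kappa]\text{ is good}\}.$$
Propositions 7 and 8 give $3+2\sqrt2\le\kappa_*\le\kappa_1$.

## 5. From the spider to the vertex equation

Now let $h$ be given by (1), extended outside $D$ by a positive constant. Put
$$F_j(t,x,l)=\int_0^x\frac{dx'}{\sigma_j(t,x',l)},\qquad\pi_j(t,l)=\frac{h(t,l)\,\alpha_j(t,l)}{\sigma_j(t,0,l)}.$$
Note that $\sum_j\pi_j=1$. Fix an initial point, and set $y_0=F_{i_0}(t_0,x_0,l_0)$. For a Brownian motion $B$ with $B_{t_0}=0$, let $y=y_0+B+A$ be its Skorokhod reflection. Consider adapted solutions of

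$$l_t=l_0+\int_{t_0}^th(u,l_u)\,dA_u,\qquad t_0\le t\le T.\tag{12}$$

This is the vertex equation in another clock. Put $S_s=\inf\{t:A_t>s\}$ and restart $B$ at $S_0$. The relations $\lambda_s=l_{S_s}$ and $l_t=\lambda_{A_t}$ identify (12) with (2), up to the stopping time $A_T=\inf\{s:S_s\ge T\}$. They preserve adaptedness, since $\{s<A_t\}=\{S_s<t\}$ and $\lambda$ is continuous. By Lemma 6, equation (12) has a solution $\ell(B)$ adapted to $B$.

**Proposition 10.** (MP) has a solution. It is unique if and only if pathwise uniqueness holds for (12).

We use the balayage formula [RY, §VI.4]. If $U$ is a continuous semimartingale, $g_t$ is its last zero before $t$, and $k$ is bounded and predictable, then $d(k_{g_t}U_t)=k_{g_t}\,dU_t$. Before the first zero, $g_t$ is the initial time.

*Proof.* Below, $\mathbf 1_{i=j}$ is the indicator of the open ray $j$, and $x^j=x\mathbf 1_{i=j}$.

**Step 1: an equivalent stochastic equation.** Test (MP), after localization, with $x$ and $x^2$. This gives $d\langle x\rangle=\sigma_i^2\,dt$, so by the occupation formula no time is spent at the vertex.

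Testing with $x^j$ and $(x^j)^2$ shows that the martingale part of $x^j$ has bracket $\mathbf 1_{i=j}\sigma_j^2\,dt$. These brackets are carried by disjoint sets. Therefore

$$dx^j=\mathbf 1_{i=j}(\sigma_j\,dW+b_j\,dt)+\alpha_j\,dl,\tag{13}$$

where $dW=\sigma_i^{-1}(dx-b_i\,dt-dl)$ defines a Brownian motion. Conversely, (13) gives the martingale property in (MP), by Itô's formula for $f(t,0)+\sum_j(f_j(t,x^j)-f(t,0))$.

**Step 2: removing the coefficients.** We apply Itô's formula to $y^j=F_j(t,x^j,l)$. No regularity in $l$ is needed, because $F_j(t,0,l)=0$ and $l$ grows only at the vertex.

To justify this, first take $F=k(l)G(t,x)$, with $k$ bounded Borel, $G$ smooth and $G(t,0)=0$. The balayage formula gives Itô's formula with no $\partial_lF$ term.

Next let $F$ be Borel in $l$, smooth in $(t,x)$ and zero at $x=0$, with derivatives locally bounded uniformly in $l$. By Arzelà–Ascoli, $F$ is approximated locally in $C^{1,2}$, uniformly in $l$, by finite sums of such products. So the formula holds for $F$.

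Finally, extend $F_j$ oddly in $x$ and mollify in $(t,x)$ with an even kernel. The approximations vanish at $x=0$ and satisfy $|\partial_xF|+|\partial_{xx}F|\le C$ and $|\partial_tF|\le C(1+x)$. They and their $x$-derivatives converge pointwise. In the limit,
$$dy^j=\mathbf 1_{i=j}(dW+c_t\,dt)+\pi_j(t,l)\,dA,\qquad dA=dl/h(t,l),$$
for a progressively measurable $c$ with $|c_t|\le C(1+x_t)$.

By Skorokhod's lemma, $\sup_tx_t$ has Gaussian tails. Novikov's criterion therefore applies on short intervals. After an equivalent change of measure, $B=W+\int c\,dt$ is a Brownian motion and

$$dy^j=\mathbf 1_{i=j}\,dB+\pi_j(t,l)\,dA,\qquad dl=h(t,l)\,dA.\tag{14}$$

Summing over $j$ shows that $y=\sum y^j=y_0+B+A$ is the reflection above.

The argument is reversible, since the inverses of the $F_j(t,\cdot,l)$ satisfy the same bounds. They turn (14) into (13) with some drift of linear growth, and an equivalent change of measure replaces that drift by $b$.

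**Step 3: every solution of (12) yields one of (14).** Enlarge the space. Conditionally on $\mathcal F_T$, label the excursions of $y$ independently, giving label $j$ with probability $\pi_j(g,l_g)$ to the excursion starting at time $g$. If $y_0>0$, the initial excursion keeps the label $i_0$. Let $\mathcal F'_t$ be generated by $\mathcal F_t$ and the labelled path up to $t$. The conditional law of that path given $\mathcal F_T$ is $\mathcal F_t$-measurable, so $B$ remains a Brownian motion.

Fix $j$. Let $\bar\pi_t=\pi_j(g_t,l_{g_t})$, where $g_t$ is the last zero of $y$ before $t$, and let $\bar\pi_t=\mathbf 1_{i_0=j}$ before the first zero. By balayage,
$$d(\bar\pi y)=\bar\pi\,dB+\pi_j\,dA.$$
Put $\xi=\mathbf 1_{i=j}-\bar\pi$ and $N=\xi y$. The first equation in (14) is then equivalent to

$$dN=\xi\,dB.\tag{15}$$

For $s<t$,
$$\mathbb E[N_t\mid\mathcal F'_s\vee\mathcal F_T]=\xi_s\,y_t\,\mathbf 1_{\{y>0\text{ on }[s,t]\}}.$$
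Brownian motion stopped at zero is a martingale, so $N$ is a continuous martingale. On each excursion, $dN=\xi\,dB$. The set $\{y=0\}$ has zero Lebesgue measure. It is contained in $\{N=0\}$, which is not charged by $d\langle N\rangle$. This proves (15).

Applying Steps 3, 2 and 1 to $\ell(B)$ proves existence.

Now suppose pathwise uniqueness fails. Then some solution of (12) differs from $\ell(B)$ with positive probability, and it too yields a solution of (MP). In both constructions,
$$B=F_i(t,x,l)-y_0-\int dl/h$$
is the same functional of the path $(X,l)$. The event $\{l=\ell(B)\}$ has probability one for the first solution and not for the second. So the laws differ.

**Step 4: the labels are determined.** Consider any solution of (14) with $l=\ell(B)$. Fix $s<t$, and define $\bar\pi,\xi,N$ as above, with $s$ as the initial time. Then $N_s=0$ and (15) holds.

Take $\theta\in C^\infty[s,T]$ and $\varphi\in C_c^\infty(0,\infty)$. Let $v$ be the bounded classical solution on $[s,t]\times[0,\infty)$ of
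$$v_r+\tfrac12v_{yy}+\theta(r)v_y=0,\qquad v(r,0)=0,\qquad v(t,\cdot)=\varphi.$$
The function $v/y$ is smooth. The product rule for $N\cdot(v/y)$ gives
$$d\big(\xi_rv(r,y_r)\big)=\xi_r\,v_y(r,y_r)\,(dB_r-\theta(r)\,dr).$$
By Girsanov's theorem,
$$\mathbb E\Big[e^{\int_s^T\theta\,dB}\,\xi_t\,\varphi(y_t)\Bigm|\mathcal F_s\Big]=0.$$
These exponentials are total among the square-integrable functionals of the increments of $B$ after $s$. Also $y_t>0$ almost surely. Hence
$$\mathbb P\big(i_t=j\mid\mathcal F_s\vee\sigma(B)\big)=\bar\pi_t.$$
The right side is a fixed function of $B$ and $i_s$. By induction, this determines the joint law of $B$ and any finite set of labels, and hence the law of $(X,l)$.

Finally, assume pathwise uniqueness, and let $P_1,P_2$ solve (MP). Carry out Step 2 under the solution $(P_1+P_2)/2$. The resulting positive density $\mathcal E$ works for both $P_1$ and $P_2$. Under each $\mathcal E\cdot P_k$, equation (14) holds and $l=\ell(B)$. So $\mathcal E\cdot P_1=\mathcal E\cdot P_2$, and $P_1=P_2$. ∎

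### Proofs of Theorems 1–3

Theorem 1 is contained in Proposition 10.

**Theorems 2(a) and 3(a).** In both cases, $D$ is covered by countably many relatively open sets on each of which $h$ agrees with a good coefficient. For Theorem 2(a), this follows from continuity, (3) and the definition of $\kappa_*$, since $h$ lies between the smallest and largest $\sigma_j(t,0,l)$. For Theorem 3(a), it follows from Proposition 7.

Take two solutions of (2), and let $\rho$ be the minimum of $A_T$ and their first separation time. On $\{\rho<A_T\}$, the point $Z_\rho$ lies in one of these sets, say $U$. By right-continuity, both solutions remain in $U$ for a positive time after $\rho$.

Restart at $\rho$, stop when either solution leaves $U$, and continue both as solutions for the good coefficient. They must agree, which contradicts the definition of $\rho$. So $\rho=A_T$ almost surely, and Proposition 10 applies.

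**Theorem 2(b).** By continuity there are a point $(t_0,l_0)$ with $t_0<T$, a neighbourhood $U$ of it in $D\cap\{t<T\}$, and numbers $c>0$ and $\kappa>\kappa_*$ such that
$$\sup_U\min_j\sigma_j(t,0,l)<c<c\kappa<\inf_U\max_j\sigma_j(t,0,l).$$
Every Borel function $U\to[c,c\kappa]$ is the vertex speed of a Borel $\alpha$ with $\inf\alpha_j>0$. To see this, give each ray a small fixed weight and divide the rest between the slowest and fastest rays.

Choose a coefficient with values in $[1,\kappa]$ that is not good. From some deterministic point it has two solutions that separate, with positive probability, before leaving some bounded box. By (3), we may take the values to lie in $[c,c\kappa]$, the point to be $(t_0,l_0)$, and the box to lie in $U$.

Realize this coefficient by $\alpha$ on $U$, and take $\alpha$ uniform elsewhere. Continue the two solutions after they leave $U$. Proposition 10 gives non-uniqueness for the spider started at the vertex at $(t_0,l_0)$.

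**Theorem 3(b).** Apply Proposition 8 with $\kappa=38.5$. By (3), rescale the coefficient so that its two values lie in $(c,39c)$. Realize it by $\alpha$ on all of $D$, as above. If the $\sigma_j$ are constants, this $\alpha$ takes two values.

For every initial point, $\rho=A_T\wedge1$ has positive expectation. So pathwise uniqueness fails for (12), and Proposition 10 applies. ∎

## 6. Planar diffusions: proof of Theorem 4

We use layered coefficients, as in [N, S], with time as one of the three directions of layering. The layers are realized by convex integration, as in [DL].

Let $\Delta=\{(1,a_1,a_2):a_1,a_2>0\}$, with coordinates numbered $0,1,2$. Identify each positive vector with its multiple in $\Delta$. For $i\in\{0,1,2\}$ and $0<\theta<1$, define
$$L_{i,\theta}(a,b)=\theta\,\frac a{a_i}+(1-\theta)\frac b{b_i}.$$
Let $\mathcal M$ be the class of maps $\Delta\to\Delta$ built from the identity and the constants by finitely many operations $L_{i,\theta}$.

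**Lemma 11.** Some $F\in\mathcal M$ other than the identity has fixed points $a^\pm$ with $a_1^-\le\frac12$ and $a_1^+\ge2$.

*Proof.* Let $\overline{\mathcal M}$ be the closure of $\mathcal M$ among maps $\Delta\to\Delta$ under locally uniform convergence. It is closed under composition and under the operations $L_{i,\theta}$.

Combining the identity with a constant gives the map $a\mapsto a+a_ic$, for any positive vector $c$. Let $c$ tend to a multiple of the $i$-th basis vector, and compose the resulting maps. This shows that $\overline{\mathcal M}$ contains all positive diagonal scalings.

Let $\{i,j,k\}=\{0,1,2\}$ and $F,G\in\overline{\mathcal M}$. Multiply the $(j,k)$ coordinates of $F$ by $(2,\varepsilon)$ and those of $G$ by $(\varepsilon,2)$. Apply $L_{i,1/2}$ and let $\varepsilon\to0$. We obtain $H\in\overline{\mathcal M}$ with

$$H_j/H_i=F_j/F_i,\qquad H_k/H_i=G_k/G_i.\tag{16}$$

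Let $\mathcal R_{ji}=\{F_j/F_i:F\in\overline{\mathcal M}\}$. Taking $G=(1,1,1)$ in (16) shows that $\mathcal R_{ji}=\mathcal R_{jk}$. Taking reciprocals shows that $\mathcal R_{ij}=\mathcal R_{kj}$. Hence all six sets coincide.

The common set contains $a_1$ and the positive constants. It is closed under quotients by (16), and under averages by $L_{i,1/2}$. So it is closed under sums and products. Consequently $\overline{\mathcal M}$ contains
$$a\mapsto\Big(1,\ \frac{1+5a_1^2}{5+a_1^2},\ 1\Big).$$
This map sends each of the rectangles $[\frac15,\frac12]\times[\frac12,2]$ and $[2,5]\times[\frac12,2]$ into its interior. So does a nearby $F\in\mathcal M$, which is therefore not the identity. Brouwer's theorem gives the fixed points. ∎

**A finite recursion.** Represent $F$ by a finite binary tree of operations. Some leaf is a constant, since $F$ is not the identity. Evaluate the tree at $a^+$ and at $a^-$, and identify the identity leaves with the root.

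We obtain finitely many nodes $v$ with values $a^\pm(v)$. At a constant leaf, which we call *terminal*, $a^+(v)=a^-(v)$. Every other node satisfies
$$a^\pm(v)=L_{i,\theta}\big(a^\pm(v'),a^\pm(v'')\big),$$
with the same $i,\theta,v',v''$ for both signs. A terminal node can be reached from every node.

**The coefficients.** Let $Q=(-1,1)^3$, with coordinates $(t,x_1,x_2)$. Write $\mathsf Du=(u_t,\frac12u_{x_1x_1},\frac12u_{x_2x_2})$, and fix $\delta>0$. All coefficients will equal $(1,1,1)$ outside $Q$.

At stage $n$ we have coefficients $A_n^\pm$, functions $u_n^\pm\in W^{1,2}_\infty(Q)$, and finitely many disjoint *active* boxes labelled by nonterminal nodes. On an active box labelled $v$, we require that $A_n^\pm=a^\pm(v)$ and that $\mathsf Du_n^\pm$ is a constant vector orthogonal to $a^\pm(v)$. Elsewhere $A_n^+=A_n^-$. Start with the box $Q$, labelled by the root, and
$$u_0^\pm=x_1^2-a_1^\pm t.$$

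Consider an active box $R$ labelled $v$. Fix a sign, and write $p=\mathsf Du_n^\pm$, $a'=a^\pm(v')$ and $a''=a^\pm(v'')$. Consider the 1-periodic function equal to $-a'\cdot p/a'_i$ on $(0,\theta)$ and to $-a''\cdot p/a''_i$ on $(\theta,1)$. It has mean zero, because $a^\pm(v)\cdot p=0$. Write it as $\chi'$ if $i=0$, and as $\frac12\chi''$ otherwise, with $\chi$ periodic.

Choose a box $R'\Subset R$ and a cutoff $\eta\in C_c^\infty(R;[0,1])$ equal to one on $R'$. Add to $u_n^\pm$ the function
$$\eta N^{-1}\chi(Nt)\quad\text{if }i=0,\qquad\eta N^{-2}\chi(Nx_i)\quad\text{otherwise}.$$
This cuts $R'$ into slabs, the same for both signs, which we label $v'$ and $v''$. On each slab the new $\mathsf Du$ is constant and orthogonal to the new coefficient. On $R\setminus R'$, set both coefficients equal to $(1,1,1)$. This region and the terminal slabs are never modified again.

On $R\setminus R'$ we have $|\mathsf Du|\le C|p|+O(1/N)$, with $C$ independent of $R'$. Choosing first $R'$ close to $R$ and then $N$ large, we ensure that for all $n$,

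$$\sup_Q|u_n^\pm-u_0^\pm|\le\delta,\qquad\|A_n^\pm\cdot\mathsf Du_n^\pm\|_{L^3(Q)}\le\delta.\tag{17}$$

We can also give each child at least the fraction $\frac12\min(\theta,1-\theta)$ of the volume of $R$. The active volume then decays geometrically. So $A_n^+$ and $A_n^-$ converge a.e. to the same Borel coefficient $A=(1,a_1,a_2)$, which takes finitely many values.

**Two laws.** We use the following standard facts for planar equations with bounded, uniformly elliptic Borel coefficients [K, §§2.2, 2.6, 2.10]. Weak solutions exist, and Itô's formula holds for $W^{1,2}_\infty$ functions. If $\rho$ is the exit time of $(t,X_t)$ from a bounded box, then
$$\mathbb E\int_0^\rho|f(t,X_t)|\,dt\le C\|f\|_{L^3},$$
where $C$ depends only on the box and the ellipticity bounds. This estimate also implies that, when the coefficients converge a.e. with common bounds, weak limits of solutions solve the limiting equation.

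Take solutions from $X_0=0$ for $A_n^\pm$, and let $\rho$ be the exit time from $Q$. Itô's formula and (17) give
$$\big|\mathbb E\big[(X^1_\rho)^2-a_1^\pm\rho\big]\big|\le C\delta,$$
with $C$ independent of $n$ and $\delta$.

By tightness, pass to weak limits $P^\pm$. Both solve the equation for $A$. The inequality persists, because nondegeneracy makes $\rho$ almost surely continuous under the limit laws.

If $P^+=P^-$, subtraction gives $\frac32\mathbb E\rho\le2C\delta$. On the other hand,
$$1\le\mathbb E[\rho+|X_\rho|^2]\le C'\,\mathbb E\rho,$$
with $C'$ independent of $\delta$. For small $\delta$ these are incompatible, so $P^+\ne P^-$. ∎
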